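\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Note}{Note}
\newtheorem{Ex}{Example}
\numberwithin{equation}{section}
\newcommand{\M}{{\mathbb M}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\on}{\overline{\nabla}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Spacelike Flow without Curvature Conditions]{Mean Curvature Flow and Maximal Submanifolds in Indefinite Manifolds without Curvature Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in every signature, a weak mean curvature flow of compact spacelike submanifolds that exists for all time in convex domains of arbitrary curvature. Its smooth part has non-decreasing volume and subconverges to a maximal submanifold. We also prove that, in any indefinite manifold, a volume maximizing submanifold is smooth outside a closed set of zero volume.
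\end{abstract}
\maketitle
\tableofcontents

The purpose of this paper is to develop an existence and regularity theory for spacelike submanifolds of higher codimension that makes no assumption on the ambient curvature. Tangent planes may then reach the light cone, so we work with {\it weakly spacelike} submanifolds: Lipschitz submanifolds whose induced metric is positive semi-definite. For the flow we prove:

\begin{Thm}\label{t:1}
Let $(\M,\G)$ be a convex domain of signature $(n,m)$, as in Definition \ref{d:dom}, and let $\Sigma_0$ be a smooth spacelike section in its core.

Then there is a weak mean curvature flow ${\mathcal M}\subset\M\times[0,\infty)$, each of whose slices ${\mathcal M}_t$ is a non-empty union of weakly spacelike sections, with the following properties.
\begin{enumerate}
\item[(i)] ${\mathcal M}_t$ is the smooth mean curvature flow of $\Sigma_0$ for as long as the latter exists.
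\item[(ii)] Let ${\mathcal R}_t\subset{\mathcal M}_t$ be the regular part, near which ${\mathcal M}$ is a smooth spacelike mean curvature flow. There is a bounded non-decreasing function ${\mathcal V}$ such that
\[
\Vol({\mathcal R}_t)={\mathcal V}(t)\geq\Vol(\Sigma_0)\qquad\mbox{for almost every } t>0.
\]
\item[(iii)] For any $t_j\to\infty$, a subsequence of the time translates ${\mathcal M}-t_j$ converges to a weak flow, smoothly near the regular part of the limit. At almost every time this regular part has zero mean curvature and volume $\lim_{t\to\infty}{\mathcal V}(t)$.
\end{enumerate}
\end{Thm}

The flow is a limit of approximating flows, and ${\mathcal V}$ is the limit of their volumes. Thus (ii) says that none of this volume ends up in the singular set. In the stationary case nothing at all is required of the ambient manifold:

\begin{Thm}\label{t:2}
Let $\Sigma$ be an $n$-dimensional weakly spacelike submanifold that locally maximizes volume in a manifold with a smooth metric of signature $(n,m)$.

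Then, outside a closed subset of zero volume, $\Sigma$ is a smooth spacelike submanifold with zero mean curvature.
\end{Thm}

Maximizers exist in great generality (Corollary \ref{c:exist}), so this gives partially regular maximal submanifolds in every signature.

Both theorems rest on a local gradient estimate, Proposition \ref{p:reg}: a weak solution that is uniformly close to a spacelike plane is smooth and spacelike. No bound on the tilt of its tangent planes is assumed. Theorem \ref{t:1} needs a second estimate, Proposition \ref{p:key}, because nearly null parts of a submanifold can move at unbounded speed.

In codimension one the theory is well developed. Maximal hypersurfaces were constructed by Bartnik and Simon \cite{BS} and Bartnik \cite{B1}, and the regularity of variational solutions in general spacetimes is the subject of \cite{B2}. The flow was studied by Ecker and Huisken \cite{EH} under the timelike convergence condition, and by Gerhardt \cite{Ger} without it.

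In higher codimension, Guilfoyle and Klingenberg \cite{GK} study long-time existence under a timelike curvature condition, and point to Gerhardt's result and to the need for barriers if the flow is to converge. Their paper is our starting point. Other results concern flat space \cite{LL,Li}, pseudo-hyperbolic space \cite{SST}, products with ordered curvatures \cite{LS}, or metrics with a sign condition on the curvature of null planes \cite{BLMR}. In each case the curvature is used to keep the tangent planes away from the light cone.

The closest work on weak solutions is that of Herv\'as \cite{Her}, who constructs spacelike Brakke flows in flat space and proves local regularity under a uniform tilt bound, and of Troubat \cite{Tr}, who solves a Plateau problem in higher signature among Lipschitz maps. The model for Theorem \ref{t:2} is the partial regularity theorem of De Philippis and Figalli \cite{DF} for optimal transport; see Example \ref{x:ot}. To our knowledge, no regularity theorem was previously available for general metrics in higher codimension.

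We borrow several ideas. The flow is built by Ilmanen's elliptic regularization \cite{Il}, with a monotone value function as in \cite{RSSS}. Testing a submanifold with ambient functions follows Ambrosio and Soner \cite{AS}, and deriving regularity from such tests follows Savin \cite{Sa}; see also \cite{DGS}. The two-point argument in Section \ref{s:grad} is that of Ishii and Lions \cite{IL}. What we add is that ambient deformations which widen the light cones supply enough competitors to run these arguments, whatever the curvature.

We begin with examples. Sections \ref{s:weak} and \ref{s:bar} set up weak solutions, Section \ref{s:grad} proves the gradient estimate and Section \ref{s:max} deduces Theorem \ref{t:2}. The flow is constructed in Section \ref{s:ivp}, and the last section proves Theorem \ref{t:1}.

\section{Domains in indefinite manifolds}

Roughly, a convex domain is fibred by timelike submanifolds, carries a function that is convex in timelike and null directions, and has a boundary that acts as a barrier.

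\begin{Ex}[Product Manifolds]
Let $(N,g_1)$ be a closed Riemannian manifold, and let $B$ be a small closed geodesic ball in a Riemannian manifold with metric $g_2$, or any closed geodesic ball in a Hadamard manifold. Then $N\times B$, with $\G=g_1-g_2$ and $\rho$ the squared distance from the centre of $B$, is a convex domain. Its weakly spacelike sections are the $1$-Lipschitz maps $N\to B$. No relation between the curvatures of $g_1$ and $g_2$ is needed.
\end{Ex}

\begin{Ex}[Arbitrary Curvature]
On $N\times\{y\in\R^m:|y|\leq1\}$ let $\G=w^2g_1-|dy|^2$, where $w=2-|y|^2$. For $\rho=|y|^2$ we have
\[
\on^2\rho=c\,\G+(2+c)|dy|^2,\qquad c=4|y|^2/w,
\]
so the conditions of Definition \ref{d:dom} hold strictly. They therefore hold for all metrics $C^1$-close to $\G$. Such metrics can have any prescribed curvature tensor at a given point.
\end{Ex}

\begin{Ex}[Optimal Transport]\label{x:ot}
Kim, McCann and Warren \cite{KMW} showed that the graph of an optimal map maximizes volume for a metric of signature $(n,n)$ built from the cost and the densities. The Ma--Trudinger--Wang condition is a sign condition on its curvature on certain null planes. Where it fails, optimal maps between smooth densities can be discontinuous \cite{Lo}, although they are smooth off a closed null set \cite{DF}. So one cannot expect full regularity in Theorem \ref{t:2}. The proof in \cite{DF} uses a scalar potential solving a Monge--Amp\`ere equation, which has no counterpart for a general metric.
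\end{Ex}

\begin{Ex}[Null Planes]
The graph $y=x^1$ in Minkowski space has no competitor but itself, so it maximizes volume, and it is nowhere spacelike. Hence volume cannot be replaced by Hausdorff measure in Theorem \ref{t:2}.
\end{Ex}

\section{Weakly spacelike submanifolds}\label{s:weak}

Let $\G$ be a smooth metric of signature $(n,m)$ on $\M$, with connection $\on$. A subspace is {\it spacelike} if $\G$ is positive definite on it and {\it timelike} if $\G$ is negative definite on it. A vector $\xi\neq0$ is {\it causal} if $\G(\xi,\xi)\leq0$. Unless stated otherwise, norms refer to coordinates or to an auxiliary Riemannian metric.

Coordinates $(x,y)\in\R^n\times\R^m$ are {\it $\Lambda$-adapted} if $|\G|\leq\Lambda$ and, for all $\xi'\in\R^n$ and $\xi''\in\R^m$,
\[
\G(\xi',\xi')\geq|\xi'|^2/\Lambda,\qquad \G(\xi'',\xi'')\leq-|\xi''|^2/\Lambda .
\]
Then $|\G^{-1}|\leq C(\Lambda)$, and for $\xi=(\xi',\xi'')$
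\begin{equation}\label{e:cone}
\G(\xi,\xi)\geq0\ \Rightarrow\ |\xi''|\leq C|\xi'|,\qquad\quad \G(\xi,\xi)\leq0\ \Rightarrow\ |\xi'|\leq C|\xi''|.
\end{equation}

For a linear map $p:\R^n\to\R^m$ write $g(p)_{ij}=\G(e_i+pe_i,e_j+pe_j)$.

\begin{Def}
A {\it weakly spacelike submanifold} is locally the graph of a Lipschitz map $y=u(x)$, in coordinates for which the planes $x=$ constant are timelike, with $g(Du)\geq0$ almost everywhere. Its volume measure is $d\mathrm{vol}=\sqrt{\det g(Du)}\,dx$.

It {\it locally maximizes volume} if each point lies in such a graph whose volume is at least that of every uniformly close weakly spacelike graph agreeing with it off a compact set. The same definition applies to a weighted volume $e^\omega d\mathrm{vol}$.
\end{Def}

Weakly spacelike graphs in a compact region are uniformly Lipschitz, as in (\ref{e:cone}). The next lemma uses the calibration inequality of Mealy \cite{Me}.

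\begin{Lem}\label{l:usc}
If weakly spacelike graphs $u_k$ converge uniformly to $u$, then $u$ is weakly spacelike, and every weak limit of their volume measures is at most the volume measure of $u$.
\end{Lem}
\begin{proof}
The first claim holds because $g(p)(\xi,\xi)$ is concave in $p$. For $q$ with $g(q)>0$ set
\[
a_q(p)=\det\big[\G(e_i+pe_i,e_j+qe_j)\big]\big/\sqrt{\det g(q)} .
\]
This is the determinant of the orthogonal projection from the graph of $p$ to the graph of $q$. The projection has timelike kernel, so it does not decrease $\G$, and it is injective on the graph of $p$ when $g(p)\geq0$. Such $p$ form a convex set containing $q$. Hence $\sqrt{\det g(p)}\leq a_q(p)$ on this set.

The infimum of $a_q(p)$ over $q$ is $\sqrt{\det g(p)}$. To see this, choose linear coordinates in which $\G$ is standard and $p$ is diagonal, and let $q=\lambda p$ with $\lambda\uparrow1$.

Finally, $a_q(Du_k)$ is a combination of minors of $Du_k$ with uniformly convergent coefficients, so it converges weakly to $a_q(Du)$ on the open set where $g(q)>0$. Taking the infimum over rational $q$ finishes the proof.
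\end{proof}

\begin{Def}
A symmetric bilinear form $S$ is {\it admissible} if it is positive on causal vectors. We write
\[
\tau(S)=\inf\{\tr_PS\;:\;P\mbox{ is a spacelike $n$-plane}\}.
\]
\end{Def}

If $\{\nu_\alpha\}$ is an orthonormal basis of $P^\perp$, then
\begin{equation}\label{e:trace}
\tr_PS=\tr_\G S+\sum_\alpha S(\nu_\alpha,\nu_\alpha).
\end{equation}
In particular $\tr_PS\geq\tr_\G S$ whenever $S\geq0$ on causal vectors.

\begin{Def}\label{d:dom}
A {\it convex domain} is a compact manifold with boundary $(\M,\G)$, with a submersion $\pi:\M\to N$ onto a closed $n$-manifold and a smooth function $\rho$, such that
\begin{enumerate}
\item[(a)] the fibres of $\pi$ are timelike,
\item[(b)] $\on^2\rho$ is admissible everywhere,
\item[(c)] $\partial\M$ is the set where $\rho$ is maximal and, for some $\rho_0<\max\rho$, the vector $\on\rho$ is timelike and $\tau(\on^2\rho)\geq0$ on $\{\rho\geq\rho_0\}$.
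\end{enumerate}
The {\it core} is $\{\rho\leq\rho_0\}$, and a {\it section} is a section of $\pi$.
\end{Def}

The set of spacelike planes is not compact. The following two lemmas compensate for this.

\begin{Lem}\label{l:pin}
In $\Lambda$-adapted coordinates let $T=\{y=0\}$. There is $C=C(n,m,\Lambda)$ such that, for every symmetric $S$ and every $K>C|S|$, the form $S+K|dy|^2$ is admissible and
\[
\tau(S+K|dy|^2)\geq\tr_TS-C|S|^2/K .
\]
\end{Lem}
\begin{proof}
Admissibility follows from (\ref{e:cone}). Let $P$ be the graph of $p$, put $g=g(p)$, and let $E=\tr(g^{-1}p^Tp)=\tr_P|dy|^2$. We have $|p|\leq C$, $g\leq CI$ and $I\leq C(g+p^Tp)$. Hence $|p|^2\leq CE$ and $|g^{-1}|\leq C(1+E)$. From $g^{-1}-g(0)^{-1}=g^{-1}(g(0)-g)g(0)^{-1}$ we obtain
\[
|\tr_PS-\tr_TS|\leq C|S|(1+E)|p|\leq C|S|(\sqrt E+E).
\]
Add $KE$ and minimize over $E$.
\end{proof}

\begin{Lem}\label{l:cont}
Admissibility is an open condition on $(\G,S)$, and $\tau$ is continuous at admissible forms. If $S$ is admissible and $b\geq0$, then $S+b\,dz^2$ is admissible for the metric $\G+dz^2$ of signature $(n+1,m)$, and $\tau(S+b\,dz^2)\geq\tau(S)+b$.
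\end{Lem}
\begin{proof}
Using an orthonormal frame we may keep $\G$ fixed. On causal vectors $S(\xi,\xi)\geq c|\xi|^2$. So adding $S'$ to $S$ changes the sum in (\ref{e:trace}) by a factor between $1-|S'|/c$ and $1+|S'|/c$. This proves the first sentence.

If $(\xi,\zeta)$ is causal for $\G+dz^2$, then $\xi$ is causal for $\G$. If $(\nu_\alpha,\zeta_\alpha)$ is an orthonormal timelike $m$-frame, then the matrix $-\G(\nu_\alpha,\nu_\beta)=\delta_{\alpha\beta}+\zeta_\alpha\zeta_\beta$ is at least the identity. As $S$ is positive on the span of the $\nu_\alpha$, the sum $\sum S(\nu_\alpha,\nu_\alpha)$ is at least the corresponding sum for an orthonormal basis of this span. Now apply (\ref{e:trace}).
\end{proof}

\section{Barriers and weak flows}\label{s:bar}

A weakly spacelike submanifold cannot be deformed freely, since it might acquire timelike tangent vectors. We therefore deform only by gradients of suitably convex functions.

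\begin{Def}
A smooth function $f$ is a {\it barrier} at a point, for the weight $e^\omega$, if at that point $\on^2f$ is admissible and $\tau(\on^2f)+\G(\on\omega,\on f)>0$.
\end{Def}

By Lemma \ref{l:cont} this is an open condition.

\begin{Lem}\label{l:def}
Let $\Sigma$ be a compact weakly spacelike graph, and let $\Phi_s$ be the flow of $\on F$, where $F\in C^3$ and $\on^2F\geq0$ on causal vectors along the flow lines from $\Sigma$.
\begin{enumerate}
\item[(a)] For small $s\geq0$, $\Phi_s(\Sigma)$ is a weakly spacelike graph. Its weighted volume element ${\mathcal J}_s$, pulled back to $\Sigma$, satisfies
\begin{equation}\label{e:jac}
\partial_s\log{\mathcal J}_s=\tr_P\on^2F+\G(\on\omega,\on F)
\end{equation}
wherever it is positive. Here $P$ is the tangent plane of $\Phi_s(\Sigma)$.
\item[(b)] Let $f$ be a barrier on the part of $\{f\geq a\}$ near $\Sigma$. Let $\Theta$ be smooth and convex, zero on $(-\infty,a]$ and strictly increasing on $[a,\infty)$. Then $F=\Theta(f)$ satisfies the hypothesis above and ${\mathcal J}_s\geq{\mathcal J}_0$. For $a'>a$ and small $s>0$,
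\[
{\mathcal J}_s-{\mathcal J}_0\geq c(s)\,e^{\omega\circ\Phi_s}>0\qquad\mbox{on }\Sigma\cap\{f\geq a'\}.
\]
The range of $s$ and the constant $c(s)$ depend only on $\Theta$, $a'$, the Lipschitz constant of $\Sigma$, bounds for $f$ and $\G$ and their derivatives, and the margins in the two barrier inequalities.
\end{enumerate}
\end{Lem}
\begin{proof}
The projection of $\Phi_s(x,u(x))$ differs from the identity by a map with small Lipschitz constant, so $\Phi_s(\Sigma)$ is a Lipschitz graph. Let $\xi$ be tangent to $\Sigma$, and put $\xi_s=d\Phi_s(\xi)$ and $\gamma(s)=\G(\xi_s,\xi_s)$. Then $\gamma'=2\on^2F(\xi_s,\xi_s)$, which is non-negative whenever $\gamma\leq0$. So $\gamma$ stays non-negative. The same formula gives (\ref{e:jac}).

In (b) the flow fixes $\{f\leq a\}$, and $\on^2F=\Theta'\on^2f+\Theta''df^2$. Along the flow lines from $\{f\geq a'\}$, this form is uniformly admissible and the right side of (\ref{e:jac}) is at least some $c>0$. By uniform admissibility $\gamma'\geq c|\xi|^2-C\gamma$, so $\gamma(s)\geq cs|\xi|^2$. Thus ${\mathcal J}_s\geq cs^{n/2}e^{\omega\circ\Phi_s}$ and ${\mathcal J}_0\leq e^{-cs}{\mathcal J}_s$, which gives the estimate. Every point of $\{f>a\}$ is covered by some $a'$.
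\end{proof}

\begin{Prop}\label{p:visc}
If $\Sigma$ locally maximizes weighted volume, then no function has a local maximum on $\Sigma$ at a point where it is a barrier.
\end{Prop}
\begin{proof}
Otherwise, make the maximum strict by subtracting a quartic term, and apply Lemma \ref{l:def}(b) with $a$ slightly below the maximum. The deformation is compactly supported and increases the weighted volume.
\end{proof}

Along a smooth flow, $(\frac{d}{dt}-\triangle)f=\partial_tf-\tr_{T\Sigma_t}\on^2f$ for every ambient function $f$. This suggests the following.

\begin{Def}
A closed set ${\mathcal M}\subset\M\times I$ is a {\it weak mean curvature flow} if no function $f$, of class $C^2$ in space and $C^1$ in time, has a local maximum on ${\mathcal M}$ at an interior time and at a point where $\on^2f$ is admissible and $\partial_tf<\tau(\on^2f)$.
\end{Def}

We approximate such flows by stationary objects in one more dimension. For $h>0$, equip $\M\times\R$ with the metric and weight
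\[
\G_h=\G+h^{-1}dt^2=\G+dz^2,\qquad z=t/\sqrt h,\qquad \omega=-t/h .
\]
Then $\G_h(\on\omega,\on f)=-\partial_tf$, and the Hessian of $\G_h$ is
\begin{equation}\label{e:hessh}
\on_h^2f=\on^2f+2\sqrt h\,d(\partial_tf)\,dz+h\,\partial_t^2f\,dz^2 .
\end{equation}

\begin{Def}
An {\it $h$-flow} is a weakly spacelike graph $y=u(x,t)$ in $(\M\times\R,\G_h)$ on which no function has an interior local maximum at a point where it is a barrier for $e^{-t/h}$.
\end{Def}

An $h$-flow is Lipschitz in $(x,z)$, with a constant independent of $h$. Dividing lengths by $r$ and time by $r^2$ turns an $h$-flow into an $(h/r^2)$-flow.

\begin{Lem}\label{l:stab}
A local Hausdorff limit of $h$-flows with $h\to0$ is a weak mean curvature flow. If $\Sigma\subset\M$ locally maximizes volume, then $\Sigma\times\R$ is an $h$-flow for every $h$.
\end{Lem}
\begin{proof}
Suppose $f$ violates the definition of a weak flow. We may make the maximum strict and, by Lemma \ref{l:cont}, mollify $f$. Then $f$ has nearby local maxima on the $h$-flows. By (\ref{e:hessh}) and Lemma \ref{l:cont} it is a barrier there for small $h$, which is impossible.

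Now suppose a barrier $f$ has a local maximum on $\Sigma\times\R$. There $\partial_tf=0$ and $\partial_t^2f\leq0$. Taking traces over the planes $P\oplus\R\partial_z$ shows that $f(\cdot,t)$ is a barrier in $\M$ for $\omega=0$. This contradicts Proposition \ref{p:visc}.
\end{proof}

\section{The gradient estimate}\label{s:grad}

Write $Q_r=\{|x|<r,\ |t|<r^2\}$. In this section the coordinates on $\{|x|<1,|y|<1\}$ are $\Lambda$-adapted, and constants depend only on $n$, $m$ and $\Lambda$ unless stated otherwise.

\begin{Prop}\label{p:flat}
There are $\theta,\delta\in(0,\frac14)$ and $C$ with the following property. Let $h\leq1$, $\ep\leq\delta^4$ and $|\partial\G|\leq\delta\ep$. If $u$ is an $h$-flow over $Q_1$ with $|u|\leq\ep$, then there is an affine map $\ell(x)$ with
\[
|\ell(0)|+|D\ell|\leq C\ep,\qquad\quad |u-\ell|\leq\theta^{3/2}\ep\quad\mbox{on }Q_\theta .
\]
\end{Prop}
\begin{proof}
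Put $v=u/\ep$ and $\eta=\sqrt\delta$. For a unit vector $e\in\R^m$ let
\[
w_e=e\cdot v+\tfrac12\eta|v|^2,
\]
so that $|w_e|\leq2$. Let $a^{ij}$ be the inverse of $g(0)$ at the origin, and let
\[
L\psi=a^{ij}\psi_{ij}+h\psi_{tt}=a^{ij}\psi_{ij}+\psi_{zz}.
\]
We write $D^2$ for the coordinate Hessian in $X=(x,z)$.

\medskip
{\it Step 1: a scalar inequality.} Suppose $w_e-\psi$ has a local maximum at a point where
\begin{equation}\label{e:range}
|D_x\psi|\leq1/\ep,\qquad\quad 1+|D^2\psi|\leq\delta/\ep^2 .
\end{equation}
We claim that, if $\delta$ is small, then at this point
\begin{equation}\label{e:lin}
\psi_t-L\psi\leq C\eta\,(1+|D^2\psi|).
\end{equation}
Indeed, $f=e\cdot y/\ep+\eta|y|^2/(2\ep^2)-\psi$ has a local maximum on the graph. Its derivatives in $x$ and $y$ are $O(1/\ep)$, and the Christoffel symbols are $O(\delta\ep)$. Hence
\[
\on_h^2f=K|dy|^2+S,\qquad K=\eta/\ep^2,\qquad S=-D^2\psi+O(\delta).
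\]
By (\ref{e:range}), $|S|\leq C\eta K$. Lemma \ref{l:pin}, in signature $(n+1,m)$, shows that $\on^2_hf$ is admissible and that
\[
\tau(\on_h^2f)\geq-L\psi-C\eta(1+|D^2\psi|).
\]
As $f$ is not a barrier, $-\psi_t\geq\tau(\on_h^2f)$. This is (\ref{e:lin}).

\medskip
{\it Step 2: continuity in space.} Fix $(x_0,t_0)\in\overline Q_{1/2}$ and let $q=|x-x_0|^2+(t-t_0)^2$. We show that, for a large constant $A_0$ and then for small $\delta$,
\[
\Psi(X,X')=w_e(X)+w_{-e}(X')-A_0|X-X'|^{1/2}-20q(X)-20q(X')\leq2\eta .
\]
If not, $\Psi$ has a maximum larger than $2\eta$. There $q(X),q(X')\leq1/5$, so both points are interior. Let $r=|X-X'|$. Then $r\leq1$ if $A_0\geq4$. Since $v$ has Lipschitz constant $C/\ep$, we also have $2\eta\leq Cr/\ep+\eta$, so $r\geq\eta\ep/C$. Therefore $b=A_0r^{-3/2}$ satisfies
\[
A_0\leq b\leq CA_0(\eta\ep)^{-3/2}\leq CA_0\delta^{1/4}\cdot\delta/\ep^2 .
\]

Let ${\mathcal A}$ be the Hessian of $\phi=A_0|X-X'|^{1/2}$. It vanishes on vectors $(\xi,\xi)$. On vectors $(\xi,-\xi)$ it has eigenvalue $-b/2$ for $\xi$ parallel to $X-X'$, and $b$ for $\xi$ orthogonal to it. The theorem on sums \cite[Theorem 3.2]{CIL} gives symmetric matrices $Y,Y'$ such that $(D_X\phi,Y)$ and $(D_{X'}\phi,Y')$ lie in the closed second order superjets of $w_e-20q$ at $X$ and of $w_{-e}-20q$ at $X'$, and
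\[
-2bI\leq\begin{pmatrix}Y&0\\0&Y'\end{pmatrix}\leq{\mathcal A}+b^{-1}{\mathcal A}^2 .
\]
Thus $|Y|,|Y'|\leq2b$ and $Y+Y'\leq0$, and $Y+Y'$ has an eigenvalue at most $-b/2$.

Also $|D\phi|\leq CA_0(\eta\ep)^{-1/2}$. So for small $\delta$ the corresponding jets of $w_e$ and $w_{-e}$ satisfy (\ref{e:range}) strictly, and (\ref{e:lin}) applies to both. Add the two inequalities. The time derivatives of $\phi$ cancel, and $q_t$ and $D^2q$ are bounded because $h\leq1$. We get
\[
b/C-C\leq C\eta\,b ,
\]
with $C$ independent of $A_0$. This is false for $A_0$ large and $\delta$ small.

Taking $X'=(x_0,t_0/\sqrt h)$ and varying $e$, we conclude that
\begin{equation}\label{e:modx}
|v(x,t_0)-v(x_0,t_0)|\leq C|x-x_0|^{1/2}+2\eta .
\end{equation}

\medskip
{\it Step 3: continuity in time.} Fix $\gamma>0$. On $\{|x-x_0|\leq\frac14,\ 0\leq t-t_0\leq\frac14\}$ let
\[
\psi=w_e(x_0,t_0)+\gamma+3\eta+A|x-x_0|^2+A'(t-t_0).
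\]
By (\ref{e:modx}), $w_e\leq\psi$ on the whole boundary if $A'\geq A$ and $A$ is large, depending on $\gamma$. If $A'$ is a large multiple of $A$ and $\delta$ is small, depending on $\gamma$, then (\ref{e:lin}) excludes an interior maximum of $w_e-\psi$. Hence
\begin{equation}\label{e:modt}
|v(x_0,t)-v(x_0,t_0)|\leq\gamma+4\eta+A'(t-t_0)\qquad\mbox{for }0\leq t-t_0\leq\tfrac14 .
\end{equation}

\medskip
{\it Step 4: compactness.} Suppose the proposition fails for a sequence with $\delta\to0$, where $\theta$ and $C$ are fixed below. By (\ref{e:modx}) and (\ref{e:modt}), a subsequence of the maps $v$ converges uniformly on $\overline Q_{1/2}$ to a continuous map, again called $v$. We may assume that $a^{ij}$ converges and that $h$ converges in $[0,1]$. By (\ref{e:lin}), $e\cdot v$ is a viscosity subsolution of the constant coefficient equation $v_t=Lv$ for every $e$. So $v$ is a smooth solution.

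Its interior estimates are uniform in $h\in[0,1]$. Indeed, multiplying the equation by $v\zeta^2$ and by $v_t\zeta^2$, for a cut-off $\zeta$, gives
\[
\int(|D_xv|^2+h|v_t|^2)\zeta^2\leq C_\zeta\int_{\operatorname{supp}\zeta}|v|^2,\qquad
\int|v_t|^2\zeta^2\leq C_\zeta\int_{\operatorname{supp}\zeta}(|D_xv|^2+h|v_t|^2),
\]
and all derivatives of $v$ solve the same equation. Thus $v$ is within $C_0\theta^2$ of $v(0)+D_xv(0)x$ on $Q_\theta$, and $|D_xv(0)|\leq C_0$. Choosing $C_0\theta^{1/2}\leq1/2$ and $C=C_0+1$ gives a contradiction.
\end{proof}

\begin{Prop}\label{p:reg}
There are $\delta_1,\ep_1>0$ and $C$ with the following property. Suppose $\ep\leq\ep_1$ and $|\partial\G|\leq\delta_1\ep$. Let $u_k$ be $h_k$-flows over $Q_1$ with $h_k\to0$ and $|u_k|\leq\ep$.

Then a subsequence converges uniformly on $Q_{1/2}$ to a smooth spacelike mean curvature flow $u$, with $|Du|\leq C\ep$. The higher derivatives of $u$ satisfy interior bounds that depend only on $\G$.
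\end{Prop}
\begin{proof}
Centre the coordinates at a point $(x_0,t_0)\in Q_{1/2}$ and let $r_j=\theta^j/4$. We apply Proposition \ref{p:flat}, with $2\Lambda$ in place of $\Lambda$, successively in the coordinates
\[
(x-x_0)/r_j,\qquad (y-\ell_j(x))/r_j,\qquad (t-t_0)/r_j^2 ,
\]
with flatness $\ep_j=4\theta^{j/2}\ep$. Here $\ell_0=0$, and $\ell_{j+1}$ is $\ell_j$ plus the correction given by the proposition. Since $\sum\ep_j\leq C\ep$, these coordinates are $2\Lambda$-adapted. The derivatives of the rescaled metric are at most $Cr_j\delta_1\ep\leq\delta\ep_j$. So the iteration continues as long as $h_k\leq r_j^2$.

Consequently, for each $r\in[\sqrt{h_k},\frac14]$ there is an affine map $\ell(x)$ with
\begin{equation}\label{e:camp}
|D\ell|\leq C\ep,\qquad\quad|u_k-\ell|\leq C\ep r^{3/2}\quad\mbox{on }(x_0,t_0)+Q_r .
\end{equation}
Hence a subsequence converges uniformly, and the limit $u$ satisfies (\ref{e:camp}) for all $r\leq\frac14$. By Campanato's criterion $Du$ is H\"older continuous, $|Du|\leq C\ep$, and the tangent map $\ell$ at $(x_0,t_0)$ satisfies
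\[
|u-\ell|^2\leq C(|x-x_0|^3+|t-t_0|^{3/2}).
\]

Mean curvature flow of a graph is the system
\begin{equation}\label{e:graph}
u^\alpha_t=g^{ij}u^\alpha_{ij}+b^\alpha,\qquad b^\alpha=g^{ij}(\Gamma^\alpha-u^\alpha_k\Gamma^k)(e_i+u_i,e_j+u_j),
\end{equation}
where $g=g(Du)$ and $\Gamma$ denotes the Christoffel symbols. Suppose $e\cdot u-\psi$ has a local maximum at $(x_0,t_0)$. Then, for all $K,\kappa>0$, the function
\[
f=e\cdot y-\psi+K|y-\ell(x)|^2-\kappa|x-x_0|^2-|t-t_0|^{5/4}
\]
has a local maximum on the graph of $u$, which is a weak flow by Lemma \ref{l:stab}. Apply Lemma \ref{l:pin} with $T$ the graph of $\ell$, and let $K\to\infty$ and $\kappa\to0$. This gives $\psi_t\leq g^{ij}\psi_{ij}+e\cdot b$.

So each component of $u$ is a viscosity solution of (\ref{e:graph}), regarded as a linear scalar equation with H\"older coefficients. By comparison, it agrees on small cylinders with the classical solution that has the same boundary values. Schauder theory completes the proof.
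\end{proof}

\begin{Cor}\label{c:stat}
Suppose $\ep\leq\ep_1$ and $|\partial\G|\leq\delta_1\ep$. If a graph $u$ over $\{|x|<1\}$ locally maximizes volume and $|u|\leq\ep$, then on $\{|x|<\frac12\}$ it is smooth and spacelike, with zero mean curvature and $|Du|\leq C\ep$.
\end{Cor}
\begin{proof}
By Lemma \ref{l:stab} we may take $u_k=u$ in Proposition \ref{p:reg}.
\end{proof}

\begin{Cor}\label{c:strong}
Suppose $h_k\to0$, the graphs $u_k$ locally maximize the weighted volume of $\G_{h_k}$, and they converge uniformly to a smooth spacelike flow $u$. Then $D_xu_k\to Du$ and $\sqrt{h_k}\,\partial_tu_k\to0$ locally uniformly.
\end{Cor}
\begin{proof}
Fix a point and a small $\ep>0$. After subtracting the tangent map of $u$ and rescaling, Proposition \ref{p:reg} applies with this $\ep$.

Write $h=h_k$. By (\ref{e:camp}), on the ball of radius $\sqrt h$ in $(x,z)$ about any nearby point $X_0$, we have $|u_k-\ell|\leq Ch^{3/4}$ with $|D\ell|\leq C\ep$. The graph of $u_k$ locally maximizes the unweighted volume of the metric $e^{2(\omega-\omega(X_0))/(n+1)}\G_h$.

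Subtract $\ell$ and rescale the ball of radius $c\sqrt h$ to unit size. The derivatives of this metric are then at most $Cc$, and the height of the graph is at most $Ch^{1/4}/c$. Choose $c$ small in terms of $\ep$, and then $k$ large. Corollary \ref{c:stat}, in signature $(n+1,m)$, gives $|D_{x,z}u_k|\leq C\ep$ at $X_0$. As $|Du|\leq C\ep$ too, and $\ep$ is arbitrary, the claim follows.
\end{proof}

\section{Volume maximizers}\label{s:max}

\begin{proof}[Proof of Theorem \ref{t:2}]
The set of points near which $\Sigma$ is smooth and spacelike with zero mean curvature is open. Write $\Sigma$ locally as a graph $u$, and let $x_0$ be a point where $u$ is differentiable and $g(Du)>0$.

Subtract the tangent map from $y$. The new coordinates are $\Lambda$-adapted near the point, for some $\Lambda$. After rescaling a ball of radius $r$ to unit size, both $|\partial\G|$ and $|u|$ tend to zero with $r$. By Corollary \ref{c:stat}, the point is in our open set.

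Therefore $\det g(Du)=0$ almost everywhere on the complement, which thus has zero volume.
\end{proof}

\begin{Cor}\label{c:exist}
Let $\M$ be compact and let $\pi:\M\to N$ be a submersion with timelike fibres onto a closed $n$-manifold. If $\partial\M\neq\emptyset$, assume that near $\partial\M$ there is a barrier $\rho$, for $\omega=0$, which has timelike gradient and is maximal exactly on $\partial\M$.

Then every homotopy class of sections that contains a spacelike section contains a weakly spacelike section of greatest volume. This volume is positive, and the section is a smooth maximal submanifold outside a closed set of zero volume.
\end{Cor}
\begin{proof}
A maximizer exists by the Arzel\`a--Ascoli theorem and Lemma \ref{l:usc}. Since $\on\rho$ is timelike, the flow of $\on\Theta(\rho)$ does not increase $\rho$, and so preserves $\M$. By Lemma \ref{l:def}(b) the maximizer avoids $\partial\M$. Now apply Theorem \ref{t:2}.
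\end{proof}

Theorem \ref{t:2} applies equally in the interior of any solution of a Plateau problem.

\section{The initial value problem}\label{s:ivp}

From now on $\M$ is a convex domain and $\Sigma_0$ is as in Theorem \ref{t:1}. For small $h>0$ put $T=1/h$. Consider sections $U:N\times[0,T]\to\M$ that are weakly spacelike for $\G_h$ and equal $\Sigma_0$ at $t=0$. Their time slices are weakly spacelike, by Fubini's theorem and Lemma \ref{l:usc}.

Let $\mu$ be $\sqrt h$ times the volume measure of $U$. Where the slice is spacelike, let $V$ be its normal velocity and write $|V|^2=-\G(V,V)$. Then
\begin{equation}\label{e:mu}
d\mu=\sqrt{1-h|V|^2}\;d\mathrm{vol}_t\,dt\leq C\,dx\,dt ,
\end{equation}
where $\mathrm{vol}_t$ is the volume measure of the slice.

By Lemma \ref{l:usc} there is a section $U_h$, with measure $\mu_h$ and velocity $V_h$, that maximizes
\[
\int e^{-t/h}\,d\mu .
\]
We shall use twice that a section defined up to some time can be continued as a constant in $t$.

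\begin{Lem}\label{l:core}
$U_h$ takes values in the core, and is an $h$-flow.
\end{Lem}
\begin{proof}
Let $f=\rho+\kappa(T-t)^2$ and $a=\rho_0+\kappa T^2$, where $\kappa>0$. On $\{f\geq a\}$ we have $\rho\geq\rho_0$, so by Lemma \ref{l:cont}
\[
\tau(\on^2_hf)\geq2\kappa h>0\geq\partial_tf .
\]
Thus $f$ is a barrier there. The flow of $\on\Theta(f)$ fixes $\Sigma_0\times\{0\}$, preserves $\{t=T\}$ and does not increase $\rho$. By Lemma \ref{l:def}(b) and maximality, $f\leq a$ on the graph. Let $\kappa\to0$. The second claim now follows from Proposition \ref{p:visc}.
\end{proof}

\begin{Prop}\label{p:class}
If the smooth flow $\Sigma_t$ of $\Sigma_0$ exists on $[0,T']$, then $U_h$ converges to it uniformly on $[0,T']$.
\end{Prop}
\begin{proof}
The smooth flow consists of sections, and it stays in the core by the maximum principle. Write it locally as $w=y-u(x,t)=0$, and patch the functions $|w|^2$ by a partition of unity. This gives a function $Z$ near the flow which locally equals $k_{\alpha\beta}w^\alpha w^\beta$, with $k$ positive definite. Then
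\[
\on^2Z=2k_{\alpha\beta}\,dw^\alpha dw^\beta+S,\qquad |S|=O(|w|),
\]
and on the spacelike plane $P=\ker dw$
\[
\partial_tZ-\tr_PS=2k_{\alpha\beta}w^\alpha\big(\partial_tw^\beta-\tr_P\on^2w^\beta\big)+O(|w|^2).
\]
The bracket vanishes where $w=0$, because $w$ vanishes along the flow. By Lemma \ref{l:pin}, $\on^2Z$ is admissible and $\partial_tZ-\tau(\on^2Z)\leq C_1Z$ near the flow.

Put $f=e^{-2C_1t}Z$ and fix a small $\delta>0$. By Lemma \ref{l:cont}, $f$ is a barrier on $\{\delta\leq f\leq5\delta\}$, with margins independent of $h$ for small $h$.

Suppose that $f$ reaches $4\delta$ on the graph of $U_h$ for the first time at $z=z_1$, where $\sqrt h\,z_1\leq T'$. The graph is uniformly Lipschitz in $(x,z)$. So there is $c>0$, independent of $h$, such that $z_1>5c$ and $f\geq2\delta$ over a ball of radius $c$ centred at height $z_1-4c$.

Deform the part $\{z\leq z_1\}$ of the graph by Lemma \ref{l:def}(b), with $a=\delta$ and a small $s$ independent of $h$. The deformation changes $t$ by $O(h)$. Cut the result at $z=z_1-c$ and continue it as a constant. The weighted $\G_h$-volume gained over the ball is at least $c'e^{-(z_1-3c)/\sqrt h}$, with $c'>0$ independent of $h$. Losses occur only in $\{z\geq z_1-2c\}$, and total at most $Ce^{-(z_1-2c)/\sqrt h}$. For small $h$ this contradicts maximality.

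Hence $f<4\delta$ on the graph over $[0,T']$, and $\delta$ is arbitrary.
\end{proof}

Let $L_h(t)=\int\sqrt{1-h|V_h|^2}\,d\mathrm{vol}_t$, and define
\[
J_h(t)=\frac1h\int_t^Te^{-(t'-t)/h}L_h(t')\,dt' .
\]

\begin{Prop}\label{p:mono}
The functions $J_h$ are uniformly bounded, $J_h(0)\geq\Vol(\Sigma_0)-o(1)$, and $L_h=J_h-hJ_h'$. For almost every $t\leq T/2$,
\[
J_h'(t)\geq\frac12\int|V_h|^2\,d\mathrm{vol}_t-Ch^{-1}e^{-1/(2h^2)} .
\]
\end{Prop}
\begin{proof}
The bound follows from (\ref{e:mu}), and the identity from differentiating $J_h$. Comparing $U_h$ with the section that is constant after time $t$ gives
\[
J_h(t)\geq(1-e^{-(T-t)/h})\Vol(U_h(\cdot,t)).
\]
It remains to note that $\Vol(U_h(\cdot,t))-L_h(t)\geq\frac h2\int|V_h|^2d\mathrm{vol}_t$.
\end{proof}

The next estimate limits the speed at which volume moves from place to place. It is the only point where condition (b) of Definition \ref{d:dom} is needed inside the core. Write
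\[
{\mathcal D}=1+h\partial_t,\qquad\quad[\varphi]_h=\sum_{i+j\leq2}|\on^i(h\partial_t)^j\varphi| .
\]

\begin{Prop}\label{p:key}
Let $I\subset(0,T)$ be a compact interval. There is a measure ${\mathfrak m}_h$ on $\M\times I$ such that, for all smooth $\varphi$ supported in $\M\times I$,
\[
\Big|\int\partial_t{\mathcal D}\varphi\;d\mu_h\Big|\leq\int[\varphi]_h\,d{\mathfrak m}_h .
\]
The total mass of ${\mathfrak m}_h$ is bounded in terms of $(\M,\G,\rho)$, the length of $I$ and a positive lower bound for $\min I$.
\end{Prop}
\begin{proof}
Let $F=e^{t/h}\psi$. For a vector $(\xi,\zeta)$ tangent to $\M\times\R$, put $\sigma=\zeta/\sqrt h$. Then
\begin{gather}
e^{-t/h}\,\on_h^2F\big((\xi,\zeta),(\xi,\zeta)\big)=\on^2\psi(\xi,\xi)+2\sigma\,d({\mathcal D}\psi)(\xi)+\sigma^2{\mathcal D}^2\psi,\label{e:form}\\
e^{-t/h}\big(\tr_{\G_h}\on_h^2F-\partial_tF\big)=\tr_\G\on^2\psi+\partial_t{\mathcal D}\psi .\label{e:tr}
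\end{gather}
By adding a large constant to $\rho$ we may assume that $\rho\geq1$ and
\[
\on^2\rho(\xi,\xi)-4\,d\rho(\xi)^2/\rho\geq c|\xi|^2\qquad\mbox{for causal }\xi .
\]
Let $a=\min I-\frac12\min(1,\min I)$ and $\chi(t)=(t-a)_+^4e^{a-t}$. For $t>a$ the function $k=e^{t/h}\chi$ satisfies $k'/k\geq1/h-1$ and $kk''\geq\frac34(k')^2$. For small $h$ it follows that
\[
{\mathcal D}\chi\geq0,\qquad\chi\,{\mathcal D}^2\chi\geq\tfrac12({\mathcal D}\chi)^2,\qquad{\mathcal D}^2\chi\geq\tfrac12\chi .
\]
If $(\xi,\zeta)$ is causal, then so is $\xi$. By Young's inequality, for $\psi=\chi\rho$ the expression (\ref{e:form}) is then at least $c\chi(|\xi|^2+\sigma^2)$.

Now take $\psi=\lambda\chi\rho\pm\varphi$ with $\lambda=C\sup[\varphi]_h$. Since $\chi$ is bounded below on $I$, we have $\on_h^2F\geq0$ on causal vectors when $C$ is large. We deform $U_h$ by Lemma \ref{l:def}(a).

The deformation fixes $\{t\leq a\}$, and for small $s$ it stays in $\M\times\R$ by Lemma \ref{l:core}. At $t=T$ the $t$-component of $\on F$ is $e^{T/h}\lambda\rho\,{\mathcal D}\chi\geq0$. So the deformed graph covers $N\times[0,T]$. By (\ref{e:mu}), discarding its part in $\{t>T\}$ lowers $\int e^{-t/h}d\mu$ by at most $C\lambda s+o(s)$. Maximality, together with (\ref{e:trace}), (\ref{e:jac}) and (\ref{e:tr}), gives
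\[
\int\big(\tr_\G\on^2\psi+\partial_t{\mathcal D}\psi\big)\,d\mu_h\leq C\lambda .
\]
By (\ref{e:mu}), the terms coming from $\lambda\chi\rho$ and from $\tr_\G\on^2\varphi$ are $O(\lambda)$. Therefore
\[
\Big|\int\partial_t{\mathcal D}\varphi\,d\mu_h\Big|\leq C\sup[\varphi]_h .
\]
The integral is thus a bounded linear functional of the continuous tensor field $(\on^i(h\partial_t)^j\varphi)_{i+j\leq2}$. The Hahn--Banach and Riesz theorems represent it by a tensor-valued measure, and we take ${\mathfrak m}_h$ to be its total variation.
\end{proof}

\section{Proof of Theorem \ref{t:1}}

Let $h_k\to0$, and let $U_k$ denote $U_{h_k}$, possibly translated backwards in time by an amount between $0$ and $1/(4h_k)$. After passing to a subsequence, the graphs converge locally in the Hausdorff sense to a closed set ${\mathcal M}$, and the measures $\mu_k$ converge to a measure $\mu$.

By Lemma \ref{l:stab}, ${\mathcal M}$ is a weak flow. Call a section a {\it limit slice} at time $t$ if it is a subsequential limit of $U_k(\cdot,t_k)$ with $t_k\to t$. By Lemma \ref{l:usc}, limit slices are weakly spacelike, and ${\mathcal M}_t$ is their union.

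A point $(x,t)$ is {\it regular} if, over a neighbourhood of it in $N\times\R$, ${\mathcal M}$ is the graph of a smooth spacelike mean curvature flow. The {\it regular part} ${\mathcal R}_t$ is the part of ${\mathcal M}_t$ over regular points. Let ${\mathcal S}$ be the closed set of points that are not regular.

\begin{Prop}\label{p:ae}
The measure $\mu$ is the volume measure of ${\mathcal R}_t$ times $dt$. Moreover, for $t_1<t_2$,
\begin{equation}\label{e:energy}
\int_{t_1}^{t_2}\!\!\int_{{\mathcal R}_t}|H|^2\,d\mathrm{vol}\,dt\leq\liminf_k\int_{t_1}^{t_2}\!\!\int|V_k|^2\,d\mathrm{vol}_t\,dt ,
\end{equation}
where $H$ is the mean curvature vector and $|H|^2=-\G(H,H)$.
\end{Prop}
\begin{proof}
Over the regular set, $U_k$ converges locally uniformly. By Corollary \ref{c:strong} and (\ref{e:mu}), $d\mu=d\mathrm{vol}_t\,dt$ there. Also, $|V_k|^2$ is a positive definite quadratic form in $\partial_tu_k$ with locally uniformly convergent coefficients, so (\ref{e:energy}) follows from weak lower semicontinuity.

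It remains to show that $\mu$ has no mass over ${\mathcal S}$. We work in the interior of a compact time interval $I$, and assume that the measures of Proposition \ref{p:key} converge to ${\mathfrak m}$.

\medskip
{\it Step 1: the volume at a fixed time.} Let $\beta_k\geq0$ be a standard mollifier in $t$ of width $h_k^{3/4}$. For functions $\varphi$ on $\M$ define
\[
\mu_k^t(\varphi)=\int\varphi(p)\,\beta_k(t'-t)\,d\mu_k(p,t').
\]
Let $t_k\to t$ and $t_k'\to t'$, with $t\leq t'$. Apply Proposition \ref{p:key} to $\varphi\chi_k$, where $\chi_k$ has compact support and $\chi_k'=\beta_k(\cdot-t_k)-\beta_k(\cdot-t_k')$. The quantities $h_k\sup|\chi_k'|$, $h_k^2\sup|\chi_k''|$ and $h_k\int|\chi_k''|$ all tend to zero. Hence
\begin{equation}\label{e:pers}
\limsup_k|\mu_k^{t_k}(\varphi)-\mu_k^{t_k'}(\varphi)|\leq C\|\varphi\|_{C^2}\;{\mathfrak m}(\operatorname{supp}\varphi\times[t,t']).
\end{equation}
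Pass to a subsequence along which $\mu_k^t$ converges for rational $t$. By (\ref{e:pers}), $\mu_k^t$ then converges to a measure $\mu^t$ for all $t$ outside a countable set, and $d\mu=d\mu^t\,dt$.

During a time $h_k^{3/4}$ the slices of $U_k$ move by $O(h_k^{1/4})$. So Lemma \ref{l:usc} and (\ref{e:mu}) give:
\begin{equation}\label{e:below}
\mbox{if } U_k(\cdot,t_k)\to\Sigma,\mbox{ then every limit of }\mu_k^{t_k}\mbox{ is at most }\mathrm{vol}_\Sigma .
\end{equation}

\medskip
{\it Step 2: choice of a point.} Fix $t_0$ for which $\mu^{t_0}$ is defined, and a subsequence along which $U_k(\cdot,t_0)\to\Sigma$. By (\ref{e:below}), $\mu^{t_0}$ is carried by $\Sigma$, and its projection to $N$ has a density $\vartheta\leq\sqrt{\det g}$.

We use Rademacher's theorem, Fubini's theorem and the differentiation of measures with respect to parabolic cylinders. For almost every $t_0$, almost every $x_0$ with $\vartheta(x_0)>0$ has these properties:
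\begin{enumerate}
\item[(1)] $\Sigma$ is differentiable over $x_0$, with spacelike tangent plane, and $x_0$ is a Lebesgue point of $\vartheta$.
\item[(2)] There is $M<\infty$ such that for each $\gamma\in(0,1)$, as $r\to0$,
\[
{\mathfrak m}\big(\{|x-x_0|\leq2r\}\times[t_0,t_0+\gamma r^2]\big)\leq(M\gamma+o(1))\,r^{n+2}.
\]
\item[(3)] If $(x_0,t_0)\in{\mathcal S}$, then it is a point of parabolic density one of ${\mathcal S}$.
\end{enumerate}
It suffices to show that (1) and (2) prevent $(x_0,t_0)$ from being a density point of ${\mathcal S}$.

Choose adapted coordinates, with $x$ a coordinate on $N$, in which $(x_0,t_0)=(0,0)$ and the tangent plane of $\Sigma$ is $\{y=0\}$. Below, constants may depend on the point, but not on $\sigma$, $\gamma$ or $r$.

\medskip
{\it Step 3: nearby slices cannot escape.} Fix a small $\sigma>0$. For $|x_1|\leq r$, let $\varphi\geq0$ be a bump function which equals $1$ within distance $\sigma r$ of $(x_1,0)$, vanishes beyond distance $2\sigma r$, and has $\|\varphi\|_{C^2}\leq C(\sigma r)^{-2}$. By (1), for small $r$ and all such $x_1$,
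\[
\mu^0(\varphi)\geq c\,\vartheta(x_0)(\sigma r)^n .
\]
Choose $\gamma$ so that $M\gamma$ is much smaller than $\vartheta(x_0)\sigma^{n+2}$. By (2) and (\ref{e:pers}), for small $r$ we have $\liminf\mu_k^{t_k}(\varphi)>0$ whenever $t_k\to t\in[0,\gamma r^2]$.

By (\ref{e:below}), every limit slice at such a time meets the support of $\varphi$. Limit slices are uniformly Lipschitz. So, for large $k$,
\begin{equation}\label{e:side}
|u_k|<C_2\sigma r\qquad\mbox{on }\{|x|\leq r\}\times[0,\gamma r^2].
\end{equation}

\medskip
{\it Step 4: flatness at the parabolic scale.} Let $A=(C_2\sigma)^2$. Let $\beta(t)$ be smooth and non-decreasing, with $\beta=0$ on $[0,\gamma r^2/2]$ and $\beta(\gamma r^2)=Ar^2$. Consider
\[
f=|y|^2-A(|x|^2+C_3t+\gamma r^2)-\beta(t).
\]
On the graph of $u_k$ we have $f<0$ where $|x|=r$ or $t=\gamma r^2$, by (\ref{e:side}). At $t=0$ we have $f<0$ for small $r$ and large $k$ in our subsequence, since $\Sigma$ is tangent to $\{y=0\}$.

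In the region (\ref{e:side}), $\on^2f=2|dy|^2+S$ with $|S|\leq C(A+r)$. If $\sigma$ is small and $r\leq A$, Lemma \ref{l:pin} shows that $\on^2f$ is admissible and $\tau(\on^2f)\geq-CA$. Take $C_3=C+1$. Then by Lemma \ref{l:cont}, $f$ is a barrier in this region for large $k$. So $f$ has no interior maximum on the graph, and hence $f<0$ on it.

With $\hat r=\frac12\sqrt\gamma\,r$, this gives
\[
|u_k|\leq C\sigma\hat r\qquad\mbox{on }\{|x|\leq\hat r\}\times[0,2\hat r^2].
\]
Choose $\sigma$ so that $C\sigma\leq\ep_1$. For all small $\hat r$, Proposition \ref{p:reg} then shows that $(0,\hat r^2)+Q_{\hat r/2}$ is disjoint from ${\mathcal S}$. So $(x_0,t_0)$ is not a density point of ${\mathcal S}$.
\end{proof}

It remains to collect the pieces.

\begin{proof}[Proof of Theorem \ref{t:1}]
Construct ${\mathcal M}$ as above, without time translations. Part (i) is Proposition \ref{p:class}.

By Proposition \ref{p:mono} and Helly's theorem, we may assume that $J_{h_k}$ converges pointwise to a bounded non-decreasing function ${\mathcal V}\geq\Vol(\Sigma_0)$. Since $L_h=J_h-hJ_h'$, the projection of $\mu$ to the time axis is ${\mathcal V}(t)\,dt$. Proposition \ref{p:ae} now gives (ii).

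For (iii), let ${\mathcal V}_\infty=\lim_{t\to\infty}{\mathcal V}(t)$. Pass to a subsequence such that $t_j\geq2j$ and ${\mathcal M}-t_j$ converges to a closed set ${\mathcal M}^\infty$. Choose $h(j)$ among the $h_k$ so small that
\begin{itemize}
\item $h(j)\leq1/(4t_j)$;
\item the graph of $U_{h(j)}$ is within $1/j$ of ${\mathcal M}$, in the Hausdorff sense, over $[t_j-j,t_j+j]$;
\item $|J_{h(j)}-{\mathcal V}|\leq1/j$ at the two ends of this interval.
\end{itemize}
The translates of $U_{h(j)}$ by $-t_j$ converge to ${\mathcal M}^\infty$, which is therefore a weak flow. By Proposition \ref{p:mono}, the translates of $J_{h(j)}$ converge locally uniformly to ${\mathcal V}_\infty$, and the right side of (\ref{e:energy}) vanishes for this sequence. By Proposition \ref{p:ae}, the regular part of ${\mathcal M}^\infty$ has $H=0$, and has volume ${\mathcal V}_\infty$ at almost every time.

Finally, fix a regular point of ${\mathcal M}^\infty$. In a fixed small cylinder about it, ${\mathcal M}-t_j$ is as flat as Proposition \ref{p:reg} requires for all large $j$. So, for each such $j$, are the translates of $U_{h_k}$ for large $k$. That proposition gives derivative bounds for ${\mathcal M}-t_j$ independent of $j$, and the convergence is smooth.
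\end{proof}

\begin{Note}
Theorem \ref{t:1} does not assert that the flow is unique after its first singular time, or that each slice is a single section. It shows that the singular set carries none of the limiting volume $\mu$; we have not shown that the singular part of every limit slice has zero volume. We also do not know whether condition (b) of Definition \ref{d:dom} can be dropped inside the core, as it can in the stationary case.
\end{Note}

\end{document}
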